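\documentclass[12pt, a4paper]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\im}{Im}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\QQ}{\mathscr{Q}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\JJ}{\mathscr{J}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\TP}{\mathrm{TP}_2}
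\newcommand{\IP}{\mathrm{IP}}

\title{Finite sets of primes in the field $\CC(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Function field, independence property, tree property of the second kind, quaternion algebra, abelian variety.}
\subjclass[2020]{Primary 03C45, 12L12; Secondary 14K02, 11G15.}

\begin{document}

\begin{abstract}
We prove that $\CC(t)$, and more generally the function field of any curve over an algebraically closed field of characteristic zero, interprets the lattice of finite subsets of an infinite set. So it has the independence property and the tree property of the second kind, and it is $n$-dependent for no $n$. The finite sets appear as ramification sets of quaternion algebras over $\Q$. We deduce that every function field, over any ground field, has the tree property of the second kind.
\end{abstract}

\maketitle

\section*{Introduction}

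Let $k$ be an algebraically closed field of characteristic zero and let $K$ be the function field of a curve over $k$, for instance $K=\CC(t)$. We study the place of the pure field $K$ in Shelah's classification of first-order theories. Shelah's conjecture (see \cite{An}) says that an infinite field without the independence property is separably closed, real closed or henselian. It therefore predicts that $K$ has the independence property. The usual ways of proving this are not available: $K$ has no Artin--Schreier extensions, it is not large, and all its norm maps are surjective by Tsen's theorem.

For these reasons $\CC(t)$ has been a test case even for the weaker stable fields conjecture, on which see \cite{JTWY,CFTY}. It goes back to Denef \cite{De} that homomorphisms of elliptic curves can be seen in a rational function field, as points over quadratic extensions. In this way $\CC(t)$ defines the set of $j$-invariants with complex multiplication, but Scanlon \cite{Sc} showed that $\CC$ with a predicate for this set is stable. Recently Dembner and Franklin \cite{DF} added level structures to isogenies of elliptic curves and proved that $\CC(t)$ has the strict order property. That property does not imply the independence property, as the field $\RR$ shows.

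We prove that $K$ interprets the partial order $\Fin$ of all finite subsets of a countably infinite set (Theorem \ref{th:main}). This gives the strict order property again. It also gives the independence property, its $n$-ary versions $\IP_n$ for all $n$, and the tree property of the second kind $\TP$; we know of no earlier proof of any of these for $K$. Other ground fields are much easier, and we conclude that \emph{every} finitely generated transcendental extension of \emph{any} field has $\TP$ (Corollary \ref{cor:all}). In particular Shelah's conjecture holds for all such fields. The theory of $\Fin$ is decidable, so we do not settle whether the theory of $\CC(t)$ is decidable.

The argument has a parallel in the combinatorial geometry of field extensions. Evans and Hrushovski \cite{EH1,EH2} recover the skew field of endomorphisms of an algebraic group from an incidence relation which does not mention it. Gismatullin \cite{Gi} does this inside a field which is not algebraically closed, by working in algebraic extensions and then descending; the fields $\Q(\sqrt{-d})$ occur there in the list of coordinate fields of projective planes. Those theorems need transcendence degree at least $3$ and cannot be applied to $K$. Our groups are abelian surfaces $J$ and elliptic curves $E$. We call them incident if both are isogeny factors of one abelian fourfold from a certain fixed family. For simple $J$, incidence turns out to mean that the endomorphism algebra of $J$ is a quaternion algebra $(-1,b)$ which is split by that of $E$. Descent from quadratic extensions makes incidence definable in $K$.

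Definability and interpretability always allow parameters. A formula $\varphi(x;y)$ has $\TP$ if for every $n$ there are parameters $b_{r,s}$ ($1\le r,s\le n$) such that the formulas $\varphi(x;b_{r,s})$ with a fixed $r$ are pairwise inconsistent, while $\{\varphi(x;b_{r,s_r})\colon r\le n\}$ is consistent for all $s_1,\dotsc,s_n$. A formula $\varphi(x;y_1,\dotsc,y_n)$ has $\IP_n$ if for every $m$ there are parameters $b_{r,s}$ ($r\le n$, $s\le m$) such that each subset of $\{1,\dotsc,m\}^n$ equals
\[\{(s_1,\dotsc,s_n)\colon \varphi(a;b_{1,s_1},\dotsc,b_{n,s_n})\}\]
for some $a$. The \emph{independence property} is $\IP_1$, and it follows from $\TP$. If a structure has a formula with one of these properties, then so does every structure which interprets it.

For an abelian variety $A$ we put $\End(A)_0=\End(A)\otimes\Q$. We call an abelian fourfold \emph{Gaussian} if it has a principal polarization and an automorphism $i$ which preserves the polarization and satisfies $i^2=-1$. Let $\FF_n$ be the set of monic squarefree polynomials of degree $n$ over $k$, viewed as a subset of $k^n$. For $f\in\FF_3\cup\FF_5$, let $C_f$ be the smooth projective curve with affine equation $y^2=f(x)$, and let $J_f$ be its Jacobian.

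Section \ref{s:prel} collects known results. In Section \ref{s:quat} we determine when $J$ and $E$ are incident, and in Section \ref{s:theory} we define this relation in $K$. Section \ref{s:inter} contains the interpretation and its consequences.

We use \cite{BL} for abelian varieties, \cite{Vo} for quaternion algebras and \cite{Si} for model theory.

\section{Preliminaries}
\label{s:prel}

In this section $k$ is any algebraically closed field of characteristic zero. The following specialization theorem is due to Noot \cite{No} and, independently, Masser \cite{Ma}.

\begin{fact}\label{f:spec}
Let $\mathscr{A}$ be an abelian scheme over a smooth irreducible $k$-variety $U$, with geometric generic fibre $\mathscr{A}_{\overline\eta}$. There is $u\in U(k)$ for which the specialization map $\End(\mathscr{A}_{\overline\eta})\to\End(\mathscr{A}_u)$ is an isomorphism.
\end{fact}

Let $\NN\subset\Q_{>0}$ be the group of norms of nonzero elements of $\Q(i)$. It consists of the positive rationals which have even valuation at every prime $p\equiv3\pmod 4$. For $b\in\Q_{>0}$ let $(-1,b)$ be the quaternion algebra over $\Q$ with generators $i,j$ and relations
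\[i^2=-1,\qquad j^2=b,\qquad ij=-ji.\]
It is a skew field exactly when $b\notin\NN$. We write $\Ram(B)$ for the set of places where a quaternion algebra $B$ ramifies. For $B=(-1,b)$ this is a finite set of primes of even cardinality, and an odd prime $p$ belongs to it if and only if $p\equiv 3\pmod 4$ and $v_p(b)$ is odd. A quadratic field $M$ splits $B$, that is $B\otimes M\cong \mathrm{M}_2(M)$, if and only if no prime in $\Ram(B)$ splits in $M$.

\begin{lemma}\label{lem:exist}
(i) For every $b\in\Q_{>0}\setminus\NN$ there is $f\in\FF_5$ such that $J_f$ is simple and $\End(J_f)_0\cong(-1,b)$.

(ii) Let $U$ and $U'$ be disjoint finite sets of odd primes. There is $g\in\FF_3$ such that $\End(J_g)_0$ is an imaginary quadratic field in which the primes of $U$ split and the primes of $U'\cup\{2\}$ are inert.
\end{lemma}
\begin{proof}
(i) Every indefinite quaternion skew field over $\Q$ is the endomorphism algebra of a complex abelian surface \cite{Sh}. Spread such a surface out over a $\overline{\Q}$-variety. By Fact \ref{f:spec} there is a surface with the same algebra over $\overline{\Q}$, and hence over $k$. It is simple, since its algebra is a skew field. It is isogenous to a principally polarized surface, and a simple principally polarized surface is the Jacobian of a curve of genus $2$. Every such curve is some $C_f$ with $f\in\FF_5$.

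(ii) Choose a negative integer $d\equiv5\pmod 8$ which is a nonzero square modulo the primes of $U$ and a nonsquare modulo the primes of $U'$. Take an elliptic curve over $\overline{\Q}$ with complex multiplication by $\Q(\sqrt d)$.
\end{proof}

\begin{lemma}\label{lem:family}
There are an affine $k$-scheme $S$ of finite type and a closed subscheme of $\PP^N\times S$ whose fibres $X_s$, $s\in S(k)$, are up to isomorphism exactly the Gaussian fourfolds over $k$.
\end{lemma}
\begin{proof}
Principally polarized abelian fourfolds with a level structure of a fixed large level have a fine moduli scheme of finite type, with a projective universal family \cite[Theorem 7.9]{MFK}. The automorphisms of the fibres which preserve the polarization form a scheme of finite type over it, since their graphs have a fixed Hilbert polynomial. Take the closed subscheme given by $i^2=-1$. Cover it by finitely many affine open sets, let $S$ be their disjoint union, and pull the universal family back to $S$.
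\end{proof}

\section{Quaternion algebras in Gaussian fourfolds}
\label{s:quat}

Until Theorem \ref{th:incid} we work over $\CC$. The invariant used here is the classical discriminant of an abelian variety of Weil type (see \cite{vG}). The appearance of a quaternion algebra in Lemma \ref{lem:surf} goes back to Shimura \cite{Sh}. We include proofs, since we need the exact relation between the two.

Let $Y$ be a complex abelian variety, let $V=H_1(Y,\Q)$, and let $I$ be the complex structure on $V_\RR=V\otimes\RR$. Then $\End(Y)_0$ consists of the linear maps of $V$ which commute with $I$. A \emph{Riemann form} is an alternating form $\psi\colon V\times V\to\Q$ which is preserved by $I$ and satisfies $\psi(x,Ix)>0$ for all nonzero $x\in V_\RR$.

Suppose that $i\in\End(Y)_0$ and $i^2=-1$, so that $V$ is a vector space over $\Q(i)$. We call $\psi$ \emph{invariant} if $\psi(ix,iy)=\psi(x,y)$. For an invariant Riemann form $\psi$ and a $\Z[i]$-lattice $\Lambda\subset V$, let $\pf(\Lambda)$ be the absolute value of the Pfaffian of $\psi$ in a $\Z$-basis of $\Lambda$. Any two $\Z[i]$-lattices differ by a $\Q(i)$-linear automorphism of $V$, whose determinant over $\Q$ lies in $\NN$. Hence
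\[\delta(\psi)=\pf(\Lambda)\,\NN\ \in\ \Q_{>0}/\NN\]
does not depend on $\Lambda$. It is multiplicative in orthogonal sums. Note that the group $\Q_{>0}/\NN$ has exponent $2$.

\begin{lemma}\label{lem:lattice}
If $\delta(\psi)=1$, then there is a $\Z[i]$-lattice $\Lambda\subset V$ on which $\psi$ is integral and unimodular.
\end{lemma}
\begin{proof}
Among the $\Z[i]$-lattices on which $\psi$ is integral, choose $\Lambda$ with the least $\pf(\Lambda)$. Let $\Lambda^*$ be its dual with respect to $\psi$. The $\Z[i]$-module $\Lambda^*/\Lambda$ has order $\pf(\Lambda)^2$, and $\psi$ induces on it an alternating pairing with values in $\Q/\Z$. By minimality it has no nonzero isotropic submodule. Suppose that its $p$-primary part $G$ is nonzero.

If $p\not\equiv3\pmod4$, then a simple submodule of $G$ has order $p$. It is a cyclic group, so it is isotropic, a contradiction.

Let $p\equiv 3\pmod 4$. Then $v_p(\pf(\Lambda))$ is even, so $|G|\ge p^4$. If $G$ has exponent $p^n$ with $n\ge2$, then $p^{n-1}G$ is isotropic. Otherwise $x\mapsto\psi(x,ix)$ is a quadratic form over $\mathbb{F}_p$ in at least $4$ variables. It has a zero $x\ne0$, and $x,ix$ span an isotropic submodule. Both cases are impossible, so $\Lambda^*=\Lambda$.
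\end{proof}

\begin{lemma}\label{lem:surf}
Let $Y$ be an abelian surface, let $i\in\End(Y)_0$ satisfy $i^2=-1$, and let $b\in\Q_{>0}$.

(i) If $I=\pm i$, then $Y$ is isogenous to $(\CC/\Z[i])^2$.

(ii) If $I\neq\pm i$ and $Y$ has an invariant Riemann form $\psi$ with $\delta(\psi)=b\NN$, then $(-1,b)$ embeds into $\End(Y)_0$.

(iii) If $b\notin\NN$ and some $j\in\End(Y)_0$ satisfies $j^2=b$ and $ij=-ji$, then $Y$ has an invariant Riemann form $\psi$ with $\delta(\psi)=b\NN$.
\end{lemma}
\begin{proof}
For (i), choose a basis of $V$ over $\Q(i)$.

In (iii) we also have $I\ne\pm i$, because $j$ commutes with $I$. So assume from now on that $I\neq\pm i$. We regard $V_\RR$ as a complex plane in which $\sqrt{-1}$ acts as $i$. Then $I$ is a complex linear map with two eigenlines $L_+$ and $L_-$, on which $I=i$ and $I=-i$. In particular $\det I=1$.

Invariant alternating forms $\psi$ correspond to hermitian forms $h$ on $V$, linear in the second variable, by
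\[h(x,y)=\psi(x,iy)+\sqrt{-1}\,\psi(x,y),\qquad \psi=\im h.\]
The map $I$ preserves $\psi$ if and only if it preserves $h$. In that case $L_+$ and $L_-$ are orthogonal for $h$, and for $x=x_++x_-$ with $x_\pm\in L_\pm$ we get
\[\psi(x,Ix)=h(x_+,x_+)-h(x_-,x_-).\]
Thus one of $\pm\psi$ is a Riemann form if and only if $h$ is preserved by $I$ and has signature $(1,1)$. If moreover $h$ is diagonal with entries $a_1,a_2$ in some basis of $V$, then the invariant $\delta$ of this Riemann form is $|a_1a_2|\NN$.

Let $e_1,e_2$ be a basis of $V$ over $\Q(i)$, let $\omega$ be the determinant in this basis, and let $c\in\Q_{>0}$. Define a conjugate linear map $j_c$ by $j_ce_1=e_2$ and $j_ce_2=ce_1$. Then $j_c^2=c$, $ij_c=-j_ci$, and
\[h_c(x,y):=\omega(j_cx,y)=-\overline{x}_1y_1+c\,\overline{x}_2y_2\]
is a hermitian form of signature $(1,1)$. We have $h_c(Ix,Iy)=\omega(j_cIx,Iy)$, and $h_c(x,y)=\omega(Ij_cx,Iy)$ because $\det I=1$. Therefore
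\begin{equation}\label{e:commute}
I\text{ preserves }h_c\quad\Longleftrightarrow\quad j_c\in\End(Y)_0.
\end{equation}

(ii): Choose $e_1,e_2$ so that the form $h$ attached to $\psi$ is diagonal, with entries $a_1,a_2$. Then $c=-a_2/a_1$ is positive, $c\in b\NN$, and $h=-a_1h_c$. By (\ref{e:commute}), $j_c\in\End(Y)_0$. For $\alpha\in\Q(i)$ we have $(\alpha j_c)^2=\alpha\overline\alpha c$, and this equals $b$ for a suitable $\alpha$.

(iii): Take any $e_1\neq0$ and put $e_2=je_1$. These vectors form a basis, since $je_1=\alpha e_1$ would give $b=\alpha\overline\alpha\in\NN$. Now $j=j_b$. By (\ref{e:commute}), one of $\pm\im h_b$ is the required form.
\end{proof}

We return to an arbitrary algebraically closed field $k$ of characteristic zero.

\begin{theorem}\label{th:incid}
Let $J$ be a simple abelian surface and $E$ an elliptic curve over $k$. The following conditions are equivalent.
\begin{enumerate}
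\item[(i)] There is a Gaussian fourfold $X$ with $\Hom(J,X)\ne0$ and $\Hom(E,X)\ne0$.
\item[(ii)] $\End(J)_0\cong(-1,b)$ for some $b\in\Q_{>0}$, and $\End(E)_0$ is an imaginary quadratic field which splits $\End(J)_0$.
\end{enumerate}
\end{theorem}
\begin{proof}
The given varieties are defined over a countable algebraically closed subfield of $k$, which we embed into $\CC$. Homomorphisms, polarizations and finite subgroups of abelian varieties do not change under extensions of algebraically closed fields. The fourfold constructed below is isogenous to $J\times E^2$, so it descends to that subfield. We may therefore assume that $k=\CC$. Put $B=\End(J)_0$ and $M=\End(E)_0$. Then $B$ is a skew field acting on $H_1(J,\Q)$, so $\dim_\Q B\le4$.

(i)$\Rightarrow$(ii): Let $\psi$ and $i$ be the principal polarization and the automorphism of $X$. By Poincar\'e's reducibility theorem, $X$ is isogenous to $J\times Y$, where $Y=E\times E'$ for some elliptic curve $E'$. There are no nonzero homomorphisms between $J$ and $Y$ or their duals. Hence the decomposition
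\[H_1(X,\Q)=H_1(J,\Q)\oplus H_1(Y,\Q)\]
is preserved by $i$ and orthogonal for $\psi$. Let $\psi_J$ and $\psi_Y$ be the restrictions of $\psi$. Since $\psi$ is unimodular on $H_1(X,\Z)$, we have $\delta(\psi_J)\delta(\psi_Y)=1$. Thus
\[\delta(\psi_J)=\delta(\psi_Y)=b\NN\quad\text{for some }b\in\Q_{>0}.\]
As $J$ is simple, Lemma \ref{lem:surf} (i) and (ii) show that $(-1,b)$ embeds into $B$. So $B\cong(-1,b)$.

Now apply the same lemma to $Y$. In case (i) we get $M\cong\Q(i)$, and this field splits $(-1,b)$. In case (ii), $B$ embeds into $\End(Y)_0$. This algebra is then noncommutative, so $E'$ is isogenous to $E$ and $\End(Y)_0\cong \mathrm{M}_2(M)$. The induced map $B\otimes M\to \mathrm{M}_2(M)$ is injective, because its source is a simple algebra. It is then bijective by comparison of dimensions. So $M$ splits $B$. Since $B$ is a skew field, $M\neq\Q$, and hence $M$ is imaginary quadratic.

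(ii)$\Rightarrow$(i): We have $b\notin\NN$, as $B$ is a skew field. The algebra $B$ acts on $J$ up to isogeny. It also acts on $E^2$ up to isogeny, because $B\subset B\otimes M\cong\End(E^2)_0$. By Lemma \ref{lem:surf} (iii), both surfaces have invariant Riemann forms with $\delta=b\NN$. Their orthogonal sum $\psi$ on $V=H_1(J\times E^2,\Q)$ has $\delta(\psi)=1$. Take $\Lambda$ from Lemma \ref{lem:lattice}. Then $X=V_\RR/\Lambda$ is a Gaussian fourfold isogenous to $J\times E^2$.
\end{proof}

\section{Homomorphisms in the first-order theory of $K$}
\label{s:theory}

In this section $K=k(D)$, where $D$ is a smooth projective curve over an algebraically closed field $k$ of characteristic zero.

The field $k$ is existentially definable in $K$. Indeed, if the Fermat curve of degree $n$ has larger genus than $D$, then all its $K$-points are constant, so $k=\{a\in K\colon(\exists b)\ a^n+b^n=1\}$.

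Fix $t\in K\setminus k$ such that the map $t\colon D\to\PP^1$ has all ramification indices at most $2$ and is unramified over $\infty$. A Lefschetz pencil gives such a map. For $f\in\FF_3\cup\FF_5$ and $c\in k$ put
\[K_{f,c}=K\bigl(\sqrt{f(t+c)}\bigr).\]
The function $f(t+c)$ has odd order at each pole of $t$. So $K_{f,c}$ is a quadratic extension of $K$, ramified at these poles. We denote its nontrivial automorphism by $\sigma$.

If $K=k(t)$, then $K_{f,c}\cong k(C_f)$ and the next proposition is immediate. For other curves we adapt a method of Moret-Bailly \cite{MB}.

\begin{proposition}\label{prop:hom}
For $f\in\FF_3\cup\FF_5$ and an abelian variety $X$ over $k$,
\[\Hom(J_f,X)\neq0\quad\Longleftrightarrow\quad(\forall c\in k)\ \ X(K_{f,c})\neq X(K).\]
\end{proposition}
\begin{proof}
$\Rightarrow$: Embed $C_f$ into $J_f$, with the point at infinity as the origin. A nonzero homomorphism gives a nonconstant map $C_f\to X$ which changes sign under $y\mapsto-y$. The substitution $x=t+c$ turns it into a nonconstant point $Q\in X(K_{f,c})$ with $\sigma Q=-Q$. Torsion points are constant, so $\sigma Q\ne Q$.

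$\Leftarrow$: Assume that $\Hom(J_f,X)=0$. We look for $c$ with $X(K_{f,c})=X(K)$. Consider the fibre product over $\PP^1$
\[\DD=\{(d,e,z)\in D\times C_f\times\A^1\colon x(e)=t(d)+z\}.\]
It is a flat double cover of $D\times\A^1$, hence a flat projective family of curves over the $z$-line. The fibre $\DD_c$ is integral, with function field $K_{f,c}$. It is a fibre product of two covers of $\PP^1$ with ramification indices at most $2$, so its only singularities are nodes. For all but finitely many $c$ the two branch loci are disjoint, and then $\DD_c$ is smooth. Let $\JJ$ be the Jacobian of the generic fibre, an abelian variety over $k(z)$. Let $H$ be the group of homomorphisms $\JJ\to X$ over the algebraic closure of $k(z)$.

\begin{claim}
$H\cong\Hom(\Jac D,X)$.
\end{claim}

The absolute Galois group of $k(z)$ acts on the finitely generated group $H$ through a finite quotient. For a prime $\ell$, the group $H$ embeds equivariantly into $\Hom(T_\ell\JJ,T_\ell X)$, and the action on $T_\ell X$ is trivial. All fibres of $\DD$ are smooth or nodal, so $\JJ$ has semistable reduction at every point of $\A^1$. The inertia groups at these points therefore act unipotently on $T_\ell\JJ$ \cite[Expos\'e IX]{SGA}. Their elements act on $H$ unipotently and with finite order, hence trivially. Since $\A^1$ is simply connected in characteristic zero, every element of $H$ is defined over $k(z)$.

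The generic fibre of $\DD$ has a $k(z)$-rational point, lying over a pole of $t$. Its function field is $k(D\times C_f)$, because $z=x-t$. Also $X(k(z))=X(k)$. The Albanese property, applied to the generic fibre and then to $D\times C_f$, gives
\[H\cong X\bigl(k(D\times C_f)\bigr)/X(k)\cong\Hom(\Jac D\times J_f,X)=\Hom(\Jac D,X).\]
This proves the Claim.

Apply Fact \ref{f:spec} to the family $\Jac\DD_c\times X$, over the set of those $c$ for which $\DD_c$ is smooth. We obtain $c\in k$ such that $\DD_c$ is smooth and $\Hom(\Jac\DD_c,X)\cong H$. By the Claim, the finitely generated groups
\[X(K)/X(k)\ \subseteq\ X(K_{f,c})/X(k)\]
have the same rank. Let $Q\in X(K_{f,c})$. Then $nQ\in X(K)$ for some $n\geq1$, so $Q-\sigma Q$ is a torsion point. Thus $Q-\sigma Q$ is a constant map $\DD_c\to X$. It vanishes at the points over the poles of $t$, since $\sigma$ fixes them. Hence $Q=\sigma Q$, that is $Q\in X(K)$.
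\end{proof}

For $f\in\FF_5$ and $g\in\FF_3$, let $R(f,g)$ mean that there is a Gaussian fourfold $X$ with $\Hom(J_f,X)\ne0$ and $\Hom(J_g,X)\neq0$.

\begin{theorem}\label{th:def}
The relation $R$ and the set $\{f\in\FF_5\colon J_f\text{ is simple}\}$ are definable in $K$. If $K=k(t)$, then $R$ is defined by an existential formula.
\end{theorem}
\begin{proof}
Let $(X_s)$ be a family of abelian varieties in $\PP^N$, indexed by a constructible subset of $k^m$. Suppose that it is given by finitely many equations $F_\alpha(s,x_0,\dotsc,x_N)=0$ over $k$, homogeneous in $x_0,\dotsc,x_N$.

Write $y=\sqrt{f(t+c)}$. A point of $\PP^N(K_{f,c})$ has coordinates $u+yw$ with $u,w\in K^{N+1}$. It differs from its conjugate $u-yw$ if and only if $u$ and $w$ are linearly independent. After reduction modulo $y^2-f(t+c)$, each equation $F_\alpha(s,u+yw)=0$ becomes a pair of polynomial equations in $s,u,w,t,c$ and the coefficients of $f$. So the condition $X_s(K_{f,c})\neq X_s(K)$ is given by one existential formula in $(f,s,c)$, for each of the two degrees of $f$. By Proposition \ref{prop:hom}, the set
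\[\{(f,s)\colon\Hom(J_f,X_s)\neq0\}\]
is definable. If $K=k(t)$, then it suffices to take $c=0$, and the definition is existential.

Apply this to the family of Lemma \ref{lem:family} and quantify existentially over $s$. This defines $R$. Now apply it to the family of plane cubics $C_g$, $g\in\FF_3$. The surface $J_f$ is simple if and only if it has no nonzero homomorphism to any of them.
\end{proof}

\section{The interpretation of $\Fin$ in $K$ and corollaries}
\label{s:inter}

We can now prove the main theorem.

\begin{theorem}\label{th:main}
Let $K$ be the function field of a curve over an algebraically closed field $k$ of characteristic zero.
\begin{enumerate}
\item[(i)] The partial order $\Fin$ is interpretable in $K$.
\item[(ii)] The theory of $K$ has $\TP$, the strict order property, and $\IP_n$ for every $n\ge1$.
\item[(iii)] If $K=k(t)$, then some existential formula has the independence property.
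\end{enumerate}
\end{theorem}
\begin{proof}
Let $P$ be the infinite set of primes $p\equiv3\pmod 4$ with $p>3$. By Theorem \ref{th:def}, the set
\[\QQ=\{f\in\FF_5\colon J_f\text{ is simple and }(\exists g\in\FF_3)\ R(f,g)\}\]
is definable. The field $\Q(i)$ splits every algebra $(-1,b)$. So by Theorem \ref{th:incid}, $\QQ$ consists of those $f$ for which $\End(J_f)_0$ is a skew field of the form $(-1,b)$ with $b>0$. For $f\in\QQ$ put
\[\Sigma(f)=\Ram(\End(J_f)_0)\subset P\cup\{2,3\}.\]
By the same theorem, for $f\in\QQ$ and $g\in\FF_3$,
\begin{equation}\label{e:R}
R(f,g)\quad\Longleftrightarrow\quad
\begin{array}{l}
\End(J_g)_0\text{ is an imaginary quadratic field}\\
\text{in which no prime of }\Sigma(f)\text{ splits.}
\end{array}
\end{equation}

(i): Let $U\subset P$ be finite. Lemma \ref{lem:exist} (i), with $b=3\prod_{p\in U}p$, gives $f\in\QQ$ with $\Sigma(f)\cap P=U$. Thus $f\mapsto\Sigma(f)\cap P$ maps $\QQ$ onto the set of finite subsets of $P$. For $b=3$ we get an element $f_0\in\QQ$ with $\Sigma(f_0)=\{2,3\}$. It remains to show that for $f,f'\in\QQ$
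\[\Sigma(f)\cap P\subseteq\Sigma(f')\cap P\quad\Longleftrightarrow\quad(\forall g\in\FF_3)\ \bigl(R(f_0,g)\wedge R(f',g)\rightarrow R(f,g)\bigr).\]
If the left side holds, then $\Sigma(f)\subseteq\Sigma(f_0)\cup\Sigma(f')$, and the right side follows from (\ref{e:R}). Otherwise take $p\in(\Sigma(f)\cap P)\setminus\Sigma(f')$. By Lemma \ref{lem:exist} (ii) there is $g$ such that $\End(J_g)_0$ is an imaginary quadratic field in which $p$ splits and all primes of $\Sigma(f')\cup\{2,3\}$ are inert. Then $R(f_0,g)$ and $R(f',g)$ hold, while $R(f,g)$ fails.

(ii): By (i) it is enough to check these properties in $\Fin$. Inclusion has the strict order property. Given $m$ and $n$, identify $\{1,\dotsc,m\}^n$ with a subset of $P$, and let $b_{r,s}$ be the set of tuples whose $r$-th coordinate is $s$. With $m=n$, these parameters witness $\TP$ for the formula $\emptyset\neq x\subseteq y$. They also witness $\IP_n$ for the formula $x\cap y_1\cap\dotsb\cap y_n\ne\emptyset$, because
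\[b_{1,s_1}\cap\dotsb\cap b_{n,s_n}=\{(s_1,\dotsc,s_n)\}.\]

(iii): For $p\in P$, Lemma \ref{lem:exist} (i) with $b=p$ gives $f_p\in\QQ$ with $\Sigma(f_p)=\{2,p\}$. Let $U$ and $U'$ be disjoint finite subsets of $P$, and take $g$ from Lemma \ref{lem:exist} (ii). By (\ref{e:R}), $R(f_p,g)$ fails for $p\in U$ and holds for $p\in U'$. So $R$ has the independence property, and it is existential by Theorem \ref{th:def}.
\end{proof}

The interpretation uses only the field $k$, the relation $R$ and the simplicity of Jacobians of genus $2$. So the stability of $\CC$ with a predicate for complex multiplication \cite{Sc} does not extend to the relation $\Hom(A,X)\neq0$ between abelian varieties of dimension at most $4$.

We finish with arbitrary function fields. The remaining cases follow from the work of Chernikov, Kaplan and Simon \cite{CKS}: in positive characteristic from their theorem, and in characteristic zero from their method of obtaining $\TP$ from cosets of definable subgroups.

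\begin{corollary}\label{cor:all}
Let $K$ be a finitely generated transcendental extension of an arbitrary field. Then the pure field $K$ has $\TP$. In particular it has the independence property.
\end{corollary}
\begin{proof}
By enlarging the ground field inside $K$, we may assume that $K$ is a function field of one variable over a relatively algebraically closed subfield $k$.

Suppose that $K$ has characteristic $p>0$, and let $\pi$ be a uniformizer of a place of $K/k$. A nontrivial $\mathbb{F}_p$-linear combination of the elements $\pi^{-n}$, where $n>0$ and $p\nmid n$, has negative order prime to $p$. So it is not of the form $y^p-y$. Hence $K$ has infinitely many Artin--Schreier extensions, and by \cite[Theorem 3.1]{CKS} such a field has $\TP$.

Now let the characteristic be zero. Finite extensions of $K$ are interpretable in $K$, so we are free to make finite extensions of $k$. We first arrange that $K/k$ has a place $v_0$ of degree $1$. If $k$ is now algebraically closed, we apply Theorem \ref{th:main}. Otherwise some finite extension of $k$ has a cyclic extension of prime degree $\ell$, and this remains true after adjoining the $\ell$-th roots of unity. By Kummer theory we may thus assume that $k$ contains these roots of unity and an element $a$ which is not an $\ell$-th power.

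There are infinitely many places of degree prime to $\ell$. Indeed, if there were finitely many, some function would have order $1$ at $v_0$ and order $0$ at the others. Its divisor would have degree congruent to $1$ modulo $\ell$, which is impossible. In the residue field of such a place, $a$ is not an $\ell$-th power.

Fix $n$ and choose distinct places $v_{r,s}$ ($1\le r,s\le n$) of degree prime to $\ell$. By weak approximation take $a_r\in K$ with residue $a$ at all $v_{r,s}$ and with residue $1$ at all $v_{r',s}$, $r'\neq r$. Let $G_r\subset K^*$ be the group of norms from $K(\sqrt[\ell]{a_r})^*$. These groups are defined by one formula, with parameter $a_r$. The places $v_{r,s}$ are inert in $K(\sqrt[\ell]{a_r})$, so $v_{r,s}(G_r)\subseteq\ell\Z$.

The places $v_{r,s}$ split completely in $L_r=K(\sqrt[\ell]{a_{r'}}\colon r'\ne r)$. By weak approximation in $L_r$, there is a norm $b_{r,s}$ from $L_r$ with $v_{r,s}(b_{r,s})=1$ and $v_{r,s'}(b_{r,s})=0$ for $s'\ne s$. For a fixed $r$, the cosets $b_{r,s}G_r$ are then pairwise disjoint. On the other hand $b_{r,s}\in G_{r'}$ for all $r'\neq r$. So for any $s_1,\dotsc,s_n$ we have
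\[b_{1,s_1}\dotsm b_{n,s_n}\in b_{1,s_1}G_1\cap\dotsb\cap b_{n,s_n}G_n.\]
Thus the formula which defines these cosets has $\TP$.
\end{proof}

\end{document}
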